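\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\om{\omega}
\def\al{\alpha}
\def\ub{\overline{u}}
\def\xh{\widehat{x}}
\def\loc{_{\rm loc}}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\dive{div}

\title{\bf The Stokes paradox and the initial value problem for the Navier-Stokes system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
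We study plane incompressible flows driven by a localized force whose integral need not vanish. For the Stokes system, the velocity and the dissipation rate diverge logarithmically in time. We prove that for the Navier-Stokes system both remain bounded in time average, whatever the size of the force and its dependence on time. For a small steady force, we show that every solution obeys Lamb's logarithmic drag law on average. The proofs rest on an estimate of the velocity by the enstrophy with no logarithmic loss, which also holds for the Euler equations.
\end{abstract}

\section{Introduction}

\subsection*{The Stokes paradox.}
Consider a viscous fluid which fills the plane and is set in motion by a force $f$:
\begin{equation}\label{ns}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \dive u=0,\qquad u\bigl|_{t=0}=u_0\in H^1(\R^2).
\end{equation}
Suppose for the moment that $f$ is smooth, compactly supported and independent of time, and that $b=\int f\,dx\neq0$. If the term $u\cdot\nabla u$ is dropped, the Fourier transform gives
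\begin{equation}\label{stokes}
u(t,x)\sim\frac{b}{8\pi}\log t,\qquad \|\nabla u(t)\|_{L^2}^2\sim\frac{|b|^2}{8\pi}\log t\qquad\text{as}\quad t\to\infty .
\end{equation}
An arbitrarily weak force thus accelerates the fluid without limit. This is the evolutionary form of the Stokes paradox. According to Oseen \cite{Oseen} and Lamb \cite{Lamb}, inertia should cut off the logarithm at a distance inversely proportional to the speed. One therefore expects that no solution of \eqref{ns} behaves as in \eqref{stokes}.

The energy method cannot confirm this, because the inertial term does not appear in the energy balance. Together with a logarithmic inequality of Brezis-Gallouet type \cite{BG}, it gives
\begin{equation}\label{tlogt}
\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u(s)\|_{L^2}^2\,ds=O(t\log t),
\end{equation}
and the Stokes flow attains this rate. To our knowledge, nothing better was known for \eqref{ns} when $b\ne0$, even for a small force. For data which do not decay in space, polynomial bounds can be found in \cite{Zelik,Gallay}.

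\subsection*{Steady and time-periodic flows.}
Much more is known about steady flows. Finn \& Smith \cite{FS} justified Oseen's idea for the flow past an obstacle at small Reynolds number, see also \cite[Ch.~XII]{Galdi}. In the whole plane, Guillod \& Wittwer \cite{GW18} constructed solutions for large forces with $b=0$. The case $b\neq0$ was reached by Guillod, Korobkov \& Ren \cite{GKR}, whose work is the closest to ours. Building on \cite{GiW,Amick,KPR}, they proved that a steady flow which is unforced in an annulus $r_1<|x|<r_2$ satisfies
\begin{equation}\label{gkr}
|u^{r_1}-u^{r_2}|\leq C\Bigl(1+\frac1{r_1\max(|u^{r_1}|,|u^{r_2}|)}\Bigr)\|\nabla u\|_{L^2(r_1<|x|<r_2)},
\end{equation}
where $u^r$ is the mean of $u$ on the circle $|x|=r$. For a general vector field, the constant would be of order $\log^{1/2}(r_2/r_1)$. From \eqref{gkr} they deduced that every compactly supported force admits a steady solution with finite Dirichlet integral. Sharper forms of \eqref{gkr} are given in \cite{KR,KZ}.

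The proof of \eqref{gkr} uses the level sets of the Bernoulli function and elliptic maximum principles, and it does not extend to unsteady flows. Indeed, the inequality fails at a fixed time, since $u_0$ is arbitrary. For time-periodic forces, Galdi \cite{Galdi13} constructed solutions for small data and a nonzero velocity at infinity. Fujii \cite{Fujii} exhibited small forces with no periodic solution in a scaling-critical class.

\subsection*{Results of this work.}
We show that inertia removes the Stokes paradox from problem \eqref{ns}. The following forces are allowed.

\begin{definition}\label{def:adm}
A measurable vector field $f$ on $[0,\infty)\times\R^2$ is called \emph{admissible} if $|f(t,x)|\leq g(x)$ for some $g\in L^1\cap L^2(\R^2)$ and if $\curl f(t)$ is bounded in $L^1(\R^2)$. We then write
$[f]=\|g\|_{L^1}+\|g\|_{L^2}+\sup_t\|\curl f(t)\|_{L^1}$.
\end{definition}

Our main result, Theorem \ref{thm:main}, states that for every admissible force and every $t\geq1$,
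\begin{equation}\label{intro:main}
\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\,ds+\sup_{x\in\R^2}\int_0^t|u(s,x)|^2\,ds
\leq C\bigl(\|u_0\|_{H^1}^2+(1+[f]^2)\,t\bigr)
\end{equation}
with a universal constant $C$. No smallness, symmetry or mean-zero condition is imposed. By \eqref{stokes}, this inequality is false for the Stokes system. As an application, every admissible time-periodic force admits a periodic solution with finite Dirichlet integral (Theorem \ref{thm:per}).

For weak forces we also find the level at which the flow saturates. If $f=\delta h$ with $h$ steady and $\delta$ small, then for every $u_0$ the velocity near the force is, in time average,
\begin{equation*}
u\approx\frac{\delta\log(1/\delta)}{4\pi}\int_{\R^2}h\,dx .
\end{equation*}
This is Lamb's law, see Theorem \ref{thm:lamb}. The flow is not assumed to converge to a steady state.

The tool behind these results is a time-integrated counterpart of \eqref{gkr}, stated in Theorem \ref{thm:vel}. It holds for every viscosity, including zero. Its mechanism is as follows. By the Biot-Savart law, the speed can increase from one scale to the next only if vorticity is being carried around the point of observation. A particle which moves along a straight line turns around this point by an angle of at most $\pi$. We make use of this by testing the equation for $|\curl u|$ against the angle between the position and the direction of the flow. Multipliers of this kind go back to Morawetz \cite{Mor}, and to Lions \& Perthame \cite{LP} for transport equations. Here the direction of the flow is unknown, depends on the scale, and may change abruptly when the speed is small. We replace it at each scale by a relaxed direction, which follows the flow like a weather vane. The resulting errors are controlled by the enstrophy.

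Section \ref{sec:prelim} fixes the notation and contains estimates of local averages. The velocity estimate is proved in Section \ref{sec:vel}. Forces of arbitrary size are treated in Section \ref{sec:large}, and small forces in Section \ref{sec:small}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We write $B_r$ for the disc of radius $r$ centered at the origin, $\xh=x/|x|$, $a\wedge c=a_1c_2-a_2c_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The Leray projector is denoted by $\PP$. For a divergence free field $u\in H^1(\R^2)$ we set
\begin{equation*}
\om=\curl u,\qquad D=\|\nabla u\|_{L^2}^2=\|\om\|_{L^2}^2,
\end{equation*}
and we recall that $\Delta u=\nabla^\perp\om$. The letter $C$ denotes universal constants, unless stated otherwise.

We fix a smooth radial function $\varphi\geq0$ of integral one, supported in $\{2/3\leq|x|\leq3/4\}$, and we define
\begin{equation*}
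\varphi_r(x)=r^{-2}\varphi(x/r),\qquad \ub_r=\int_{\R^2}u\,\varphi_r\,dx .
\end{equation*}
Let $N\in C_c^\infty(B_2)$ be the radial solution of $\Delta N=\varphi_1-\varphi_2$. Explicitly,
\begin{equation}\label{defN}
\nabla N(x)=\frac{x}{2\pi|x|^2}\int_{B_{|x|}}(\varphi_1-\varphi_2)\,dy,\qquad N(0)=-\frac{\log2}{2\pi},
\end{equation}
so that $\nabla N$ is supported in $\{2/3\leq|x|\leq3/2\}$. Integration by parts gives
\begin{equation}\label{bs}
\ub_r-\ub_{2r}=-\int_{\R^2}\om\,\nabla^\perp\bigl[N(x/r)\bigr]\,dx .
\end{equation}

\subsection*{Regular solutions}
It is convenient to allow a viscosity $\nu\geq0$ and a friction coefficient $\al\geq0$:
\begin{equation}\label{nsa}
\partial_t u-\nu\Delta u+\al u+u\cdot\nabla u+\nabla p=f,\qquad\dive u=0 .
\end{equation}
Let $\nu>0$, let $f$ be admissible and let $u_0\in H^1$ be divergence free. Then \eqref{nsa} has a unique solution
\begin{equation*}
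u\in C([0,\infty);H^1)\cap L^2\loc([0,\infty);H^2),\qquad \partial_tu\in L^2\loc([0,\infty);L^2),
\end{equation*}
see {\it e.g.}~\cite[Ch.~III]{Temam}. For $\nu=0$ we consider only the Euler equations ($f=0$, $\al=0$) and solutions in $C([0,\infty);H^3)$. In both cases we call $u$ a \emph{regular solution}. When $\nu=1$, the energy and the enstrophy satisfy
\begin{align}
\frac12\frac d{dt}\|u\|_{L^2}^2+\al\|u\|_{L^2}^2+D&=\int_{\R^2}f\cdot u\,dx,\label{energy}\\
\frac{dD}{dt}+2\al D+\|\nabla\om\|_{L^2}^2&\leq\|f\|_{L^2}^2 .\label{enstrophy}
\end{align}

\subsection*{Local averages}
We measure the part of $D$ carried by the scale $r$ by a slowly varying weight, in the manner of the frequency envelopes of \cite{Tao}:
\begin{equation*}
\beta_r^2=\int_{\R^2}|\nabla u|^2\min\Bigl(\frac{|x|}r,\frac r{|x|}\Bigr)^{1/2}dx .
\end{equation*}
Clearly $\beta_r^2\leq D$, and for all $r>0$ and $\lambda\geq1$ we have
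\begin{equation}\label{env}
\sum_{j\in\mathbb Z}\beta_{2^jr}^2\leq CD,\qquad \beta_{\lambda r}\leq\lambda^{1/4}\beta_r .
\end{equation}
The Cauchy-Schwarz inequality and the Poincar\'e-Sobolev inequality for $W^{1,1}\subset L^2$ give
\begin{equation}\label{poinc}
\|u-\ub_r\|_{L^2(B_{2r})}\leq C\|\nabla u\|_{L^1(B_{2r})}\leq Cr\beta_r,\qquad
\|\om\|_{L^2(B_{2r}\setminus B_{r/2})}\leq C\beta_r .
\end{equation}
In particular, for every integer $k\geq0$,
\begin{equation}\label{incr}
|\ub_r-\ub_{2r}|\leq C\beta_r,\qquad |\ub_r-\ub_{2^kr}|\leq C\sqrt{kD}.
\end{equation}

\begin{lemma}\label{lem:nl}
Let $\zeta\in C_c^\infty(B_2)$. For every divergence free $u\in H^1$, every $a\in\R^2$ and every $r>0$,
\begin{equation*}
\Bigl|\int_{\R^2}(u\cdot\nabla u)\cdot\PP\bigl(a\,\zeta(\cdot/r)\bigr)\,dx\Bigr|\leq C(\zeta)\,|a|\,r\beta_r\bigl(|\ub_r|+\beta_r\bigr).
\end{equation*}
\end{lemma}
\begin{proof}
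By scaling we may take $r=1$ and $|a|=1$. The field $Z=\PP(a\zeta)$ is smooth, with $|Z|\leq C(1+|x|)^{-2}$ and $|\nabla Z|\leq C(1+|x|)^{-3}$. Set $w=u-\ub_1$, so that $u\cdot\nabla u=\ub_1\cdot\nabla u+\dive(w\otimes w)$.

The first term is divergence free. Its contribution is therefore $\int\zeta\,a\cdot(\ub_1\cdot\nabla u)\,dx$, which is bounded by $C|\ub_1|\beta_1$. For the second term, \eqref{env}--\eqref{incr} give
\begin{equation*}
\|w\|_{L^2(B_{2^{k+1}})}\leq C2^k\sum_{i=0}^k\beta_{2^i}\leq C2^{5k/4}\beta_1 .
\end{equation*}
Its contribution is at most $\int|w|^2|\nabla Z|\,dx\leq C\sum_{k\geq0}2^{-3k}2^{5k/2}\beta_1^2\leq C\beta_1^2$.
\end{proof}

\begin{lemma}\label{lem:dt}
For a regular solution of \eqref{nsa}, every $r>0$ and almost every $t$,
\begin{equation*}
r\Bigl|\frac{d\ub_r}{dt}+\al\ub_r\Bigr|\leq C\Bigl(|\ub_r|\beta_r+\beta_r^2+\frac{\nu^2}{r^2}+\frac{\|f\|_{L^1}}r\Bigr).
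\end{equation*}
\end{lemma}
\begin{proof}
We test \eqref{nsa} against $\PP(a\varphi_r)$ with $|a|=1$. The inertial term is estimated by Lemma \ref{lem:nl}. The force contributes at most $Cr^{-2}\|f\|_{L^1}$, because $|\PP(a\varphi_r)|\leq Cr^{-2}$. The viscous term equals $\nu\,a\cdot\int(u-\ub_r)\Delta\varphi_r\,dx$. By \eqref{poinc}, it is at most $C\nu\beta_r/r^2\leq Cr^{-1}(\beta_r^2+\nu^2/r^2)$.
\end{proof}

\section{Time averages of the velocity}\label{sec:vel}

\subsection*{Statement of the results}
The origin plays no special role in the next theorem and may be replaced by any point.

\begin{theorem}\label{thm:vel}
There is a universal constant $C$ with the following property. Let $u$ be a regular solution of \eqref{nsa}, let $\rho>0$, and let $R=2^J\rho$ with an integer $J\geq1$. Then for every $T>0$,
\begin{multline}\label{vel}
\int_0^T|\ub_\rho|^2\,dt\leq C\|\om(0)\|_{L^1(B_{2R})}\\
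+C\int_0^T\Bigl(\|\nabla u\|_{L^2}^2+|\ub_R|^2+\frac{\nu^2}{\rho^2}+\frac{\|f\|_{L^1}}\rho+\|\curl f\|_{L^1(|x|>\rho/2)}\Bigr)dt .
\end{multline}
\end{theorem}

The point is that $C$ does not depend on $J$. At a fixed time one has only $|\ub_\rho|^2\leq2|\ub_R|^2+CJ\|\nabla u\|_{L^2}^2$, and the factor $J$ cannot be removed.

\begin{corollary}\label{cor:euler}
Every regular solution of the Euler equations with initial vorticity $\om_0\in L^1$ satisfies
\begin{equation*}
\sup_{x\in\R^2}\int_0^T|u(t,x)|^2\,dt\leq C\bigl(T\|\om_0\|_{L^2}^2+\|\om_0\|_{L^1}\bigr).
\end{equation*}
\end{corollary}
\begin{proof}
The enstrophy and the energy are conserved. In \eqref{vel}, centered at $x$, we first let $J\to\infty$ with $R$ fixed. We then let $R\to\infty$, using $|\ub_R|\leq C\|u\|_{L^2}/R$.
\end{proof}

\begin{remark}
The norm of $\om_0$ in $L^1\cap L^2$ does not bound the velocity in $L^\infty$. Corollary \ref{cor:euler} says that the peaks which this allows cannot stay at one place.
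\end{remark}

\subsection*{A relaxed direction}
The direction $v/|v|$ of a vector $v(t)$ may turn arbitrarily fast when $|v|$ is small. The next lemma provides a substitute. One quantity, $m$, controls both its rate of change and its deviation from $v$.

\begin{lemma}\label{lem:vane}
Let $r>0$ and $\al\geq0$. Let $v:[0,T]\to\R^2$ be absolutely continuous, with
\begin{equation*}
r|\dot v+\al v|\leq|v|\beta+\kappa
\end{equation*}
for some nonnegative $\beta\in L^2(0,T)$ and $\kappa\in L^1(0,T)$. Then there is $e\in C^1([0,T];\R^2)$ with $|e|\leq1$ such that $m=v-|v|e$ satisfies
\begin{equation*}
r\dot e=m,\qquad \int_0^T|m|^2\,dt\leq\int_0^T(4\beta^2+8\kappa)\,dt .
\end{equation*}
\end{lemma}
\begin{proof}
Choose a unit vector $e(0)$ with $v(0)=|v(0)|e(0)$, and solve the linear equation $r\dot e=v-|v|e$. Since $r\,e\cdot\dot e\leq|v||e|(1-|e|)$, we have $|e|\leq1$. The function
\begin{equation*}
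L=\tfrac12|v|\bigl(1+|e|^2\bigr)-v\cdot e
\end{equation*}
is absolutely continuous and nonnegative, and $L(0)=0$. Where $v\neq0$, we have
\begin{equation*}
\dot L=-\frac{|m|^2}r+q\cdot\dot v,\qquad q=\tfrac12\bigl(1+|e|^2\bigr)\frac v{|v|}-e .
\end{equation*}
Observe that $q\cdot v=L\geq0$. Moreover, $\frac12(1-|e|^2)\leq1-|e|\leq|e-v/|v||$, whence $|q|\leq2|e-v/|v||$. Thus $|q|\leq4$ and $|q||v|\leq2|m|$. It follows that
\begin{equation*}
r\dot L\leq-|m|^2+2|m|\beta+4\kappa\leq-\tfrac12|m|^2+2\beta^2+4\kappa .
\end{equation*}
The last bound also holds almost everywhere on $\{v=0\}$, where $m=0$ and $L=0$. We conclude by integrating in time.
\end{proof}

\subsection*{The multiplier}
For $0<\eta\leq1$, we regularize the angle $|\psi|$, $\psi\in[-\pi,\pi]$, by the smooth periodic function
\begin{equation*}
k_\eta(\psi)=\arccos\frac{\cos\psi}{\sqrt{1+\eta^2}},\qquad\text{for which}\quad k_\eta'(\psi)=\frac{\sin\psi}{\sqrt{\sin^2\psi+\eta^2}} .
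\end{equation*}
Direct computation gives $0\leq k_\eta\leq\pi$ and
\begin{equation}\label{kprop}
|k_\eta'|\leq1,\qquad|k_\eta''|\leq\frac1\eta,\qquad|\partial_\eta k_\eta|\leq1,\qquad k_\eta'(\psi)\sin\psi\geq|\sin\psi|-\eta .
\end{equation}
For $|e|\leq1$ and $x\neq0$ we define
\begin{equation*}
H_\eta(e,x)=|e|\,k_\eta(\arg x-\arg e),\qquad H_\eta(0,x)=0 .
\end{equation*}
By \eqref{kprop}, this function takes values in $[0,\pi]$ and satisfies
\begin{equation}\label{Hprop}
\begin{gathered}
|H_\eta(e,x)-H_{\eta'}(e',x)|\leq(\pi+1)|e-e'|+|\eta-\eta'|,\\
|\nabla_xH_\eta|\leq\frac1{|x|},\qquad|\Delta_xH_\eta|\leq\frac1{\eta|x|^2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:H}
Let $v\in\R^2$, $|e|\leq1$ and $m=v-|v|e$. Then
\begin{equation*}
v\cdot\nabla_xH_\eta(e,x)\leq\frac{-|v\wedge\xh|+\eta|v|+3|m|}{|x|}.
\end{equation*}
\end{lemma}
\begin{proof}
This is clear if $e=0$. Otherwise, with $\psi=\arg x-\arg e$, we obtain from \eqref{kprop} that
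\begin{equation*}
|x|\,e\cdot\nabla_xH_\eta=-|e|^2k_\eta'(\psi)\sin\psi\leq-|e||e\wedge\xh|+\eta .
\end{equation*}
Since $v=|v|e+m$, it follows that $|x|\,v\cdot\nabla_xH_\eta\leq-|v||e||e\wedge\xh|+\eta|v|+|m|$. Finally, $|v||e|\geq|v|-|m|$, and so
\begin{equation*}
|v||e||e\wedge\xh|\geq|v||e\wedge\xh|-|m|\geq|v\wedge\xh|-2|m| .\qedhere
\end{equation*}
\end{proof}

\subsection*{Proof of Theorem \ref{thm:vel}}
For $0\leq j\leq J$, we set
\begin{equation*}
r_j=2^j\rho,\qquad v_j=\ub_{r_j},\qquad\eta_j=2^{-j/2},\qquad A_j=\{r_j/2\leq|x|\leq2r_j\},
\end{equation*}
and we write $\beta_j$ for $\beta_{r_j}$. Let $\chi\geq0$ be a smooth radial function which is positive exactly for $1/2<|x|<2$ and satisfies $\sum_{j\in\mathbb Z}\chi(2^{-j}x)=1$ for $x\ne0$. Put $\chi_j=\chi(\cdot/r_j)$ and
\begin{equation*}
I(t)=\sum_{j=0}^J\int_{\R^2}\chi_j\,|\om|\,\frac{|v_j\wedge\xh|}{|x|}\,dx .
\end{equation*}

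We have $|v_j|^2-|v_{j+1}|^2\leq2v_j\cdot(v_j-v_{j+1})$. Moreover, $\nabla N$ is radial, and $|\nabla N|\leq C\chi/|x|$. Summing over $j<J$ and using \eqref{bs}, we find that
\begin{equation}\label{tele}
|v_0|^2\leq|v_J|^2+CI(t).
\end{equation}
It remains to bound the time integral of $I$.

By Lemma \ref{lem:dt}, we may apply Lemma \ref{lem:vane} to each $v_j$ with $r=r_j$. This yields vectors $e_j(t)$ and $m_j=v_j-|v_j|e_j=r_j\dot e_j$. In view of \eqref{env},
\begin{equation}\label{mj}
\int_0^T\sum_{j=0}^J|m_j|^2\,dt\leq C\int_0^T\Bigl(D+\frac{\nu^2}{\rho^2}+\frac{\|f\|_{L^1}}\rho\Bigr)dt .
\end{equation}
Our multiplier is
\begin{equation*}
G(t,x)=\sum_{j=0}^J\chi_j(x)H_j(t,x),\qquad H_j(t,x)=H_{\eta_j}(e_j(t),x).
\end{equation*}
It is Lipschitz in $t$ and smooth in $x$. It satisfies $0\leq G\leq\pi$ and vanishes unless $\rho/2<|x|<2R$.

\begin{proposition}\label{prop:G}
Let $S_j=|u-v_j|+|m_j|+\beta_j+\eta_j|v_j|+\nu/(\eta_jr_j)$. Then
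\begin{equation*}
\partial_tG+u\cdot\nabla G+\nu\Delta G\leq-\sum_{j=0}^J\chi_j\frac{|v_j\wedge\xh|}{|x|}+C\sum_{j=0}^J\mathbf 1_{A_j}\frac{S_j}{r_j}+C\,\mathbf 1_{A_J}\frac{|v_J|}{r_J}.
\end{equation*}
\end{proposition}
\begin{proof}
By \eqref{Hprop}, we have $|\partial_tH_j|\leq C|m_j|/r_j$ and $|\Delta(\chi_jH_j)|\leq C\mathbf 1_{A_j}/(\eta_jr_j^2)$. Next, Lemma \ref{lem:H} gives
\begin{equation*}
u\cdot\nabla H_j\leq\frac{-|v_j\wedge\xh|+\eta_j|v_j|+3|m_j|+|u-v_j|}{|x|}.
\end{equation*}
Only the sum $\sum_iH_i\,u\cdot\nabla\chi_i$ remains to be estimated.

In the region $r_j\leq|x|\leq r_{j+1}$ with $0\leq j<J$, we have $\chi_j+\chi_{j+1}=1$. The sum is then equal to $(H_j-H_{j+1})\,u\cdot\nabla\chi_j$. By \eqref{Hprop}, it is at most
\begin{equation*}
\frac C{r_j}\bigl(|u-v_j|+|v_j||e_j-e_{j+1}|+\eta_j|v_j|\bigr).
\end{equation*}
From the identity
\begin{equation*}
|v_j|(e_j-e_{j+1})=(v_j-m_j)-(v_{j+1}-m_{j+1})+\bigl(|v_{j+1}|-|v_j|\bigr)e_{j+1}
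\end{equation*}
and \eqref{incr}, we get $|v_j||e_j-e_{j+1}|\leq|m_j|+|m_{j+1}|+C\beta_j$. Hence the sum is at most $C(S_j/r_j+S_{j+1}/r_{j+1})$ in this region, which is contained in $A_j\cap A_{j+1}$.

For $r_0/2\leq|x|\leq r_0$, the sum is at most $C|u|/r_0\leq CS_0/r_0$, because $\eta_0=1$. For $r_J\leq|x|\leq2r_J$, it is at most $C|u|/r_J\leq C(S_J+|v_J|)/r_J$. It vanishes everywhere else.
\end{proof}

We now use the vorticity equation
\begin{equation*}
\partial_t\om+u\cdot\nabla\om-\nu\Delta\om+\al\om=\curl f .
\end{equation*}
As in Kato's inequality \cite{Kato}, we multiply it by $G\,\om/\sqrt{\om^2+\varepsilon^2}$, integrate, and let $\varepsilon\to0$. Discarding terms of favourable sign, we obtain
\begin{multline}\label{kato}
-\int_0^T\!\!\int_{\R^2}|\om|\bigl(\partial_tG+u\cdot\nabla G+\nu\Delta G\bigr)\,dx\,dt\\
\leq\pi\|\om(0)\|_{L^1(B_{2R})}+\pi\int_0^T\|\curl f\|_{L^1(|x|>\rho/2)}\,dt .
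\end{multline}

We turn to the error terms in Proposition \ref{prop:G}. By \eqref{poinc},
\begin{equation*}
\frac1{r_j}\int_{A_j}|\om|\,dx\leq C\beta_j,\qquad\frac1{r_j}\int_{A_j}|\om||u-v_j|\,dx\leq C\beta_j^2 .
\end{equation*}
Their integral against $|\om|$ is therefore at most a constant times
\begin{equation*}
\mathcal R=\sum_{j=0}^J\beta_j\Bigl(\beta_j+|m_j|+\eta_j|v_j|+\frac{\nu\,2^{-j/2}}\rho\Bigr)+\beta_J|v_J| .
\end{equation*}
By \eqref{incr}, we have $\sum_j\eta_j|v_j|\leq C(|v_0|+\sqrt D)$. Using also \eqref{env}, we find that
\begin{equation}\label{rest}
\mathcal R\leq C\Bigl(D+\sum_{j=0}^J|m_j|^2+\sqrt D\,|v_0|+\frac{\nu^2}{\rho^2}+|v_J|^2\Bigr).
\end{equation}

Let $\mathcal Q$ denote the right-hand side of \eqref{vel} with $C=1$. Proposition \ref{prop:G}, together with \eqref{mj}, \eqref{kato} and \eqref{rest}, shows that
\begin{equation*}
\int_0^TI\,dt\leq C\mathcal Q+C\int_0^T\sqrt D\,|v_0|\,dt .
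\end{equation*}
We insert this in \eqref{tele}. By Young's inequality, the last integral contributes at most $\frac12\int_0^T|v_0|^2\,dt+C\mathcal Q$, and the first of these terms is absorbed by the left-hand side. Theorem \ref{thm:vel} is proved. \qed

\section{Large time bounds for forces of arbitrary size}\label{sec:large}

From now on $\nu=1$. The case $\al=0$ of the following theorem is \eqref{intro:main}.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every admissible $f$, every $\al\geq0$ and every divergence free $u_0\in H^1$, the solution of \eqref{nsa} satisfies
\begin{equation}\label{main}
\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\,ds+\sup_{x\in\R^2}\int_0^t|u(s,x)|^2\,ds\leq C\bigl(\|u_0\|_{H^1}^2+(1+[f]^2)\,t\bigr)
\end{equation}
for all $t\geq1$.
\end{theorem}

\begin{remark}
After division by $t$, the bound is asymptotically independent of $u_0$ and of $\al$. It concerns time averages: we do not claim that $|u(t,x)|$ is bounded at every instant.
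\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
Fix $t\geq1$, and set $K=\|u_0\|_{H^1}^2+(1+[f]^2)t$ and
\begin{equation*}
E=\sup_{s\leq t}\|u(s)\|_{L^2}^2+\int_0^tD\,ds,\qquad M=\sup_{x\in\R^2}\int_0^t|u(s,x)|^2\,ds .
\end{equation*}
Both quantities are finite, because $u$ is regular. Since $|f|\leq g$, we have $\int_0^t\!\int|f||u|\,dx\,ds\leq\|g\|_{L^1}\sqrt{tM}$. Thus \eqref{energy} gives
\begin{equation}\label{EM}
E\leq C\|u_0\|_{L^2}^2+C[f]\sqrt{tM}\leq CK+C\sqrt{KM}.
\end{equation}

We apply Theorem \ref{thm:vel} with $\rho=1$ and with a power $R$ of $2$ such that $2\sqrt t\leq R\leq4\sqrt t$. For this choice,
\begin{equation*}
\int_0^t|\ub_R|^2\,ds\leq\frac{CtE}{R^2}\leq CE,\qquad\|\om(0)\|_{L^1(B_{2R})}\leq C\sqrt t\,\|\om(0)\|_{L^2}\leq CK .
\end{equation*}
Hence $\int_0^t|\ub_1|^2\,ds\leq C(E+K)$. The Sobolev and Poincar\'e inequalities give
\begin{equation}\label{sob}
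\sup_{|x|\leq1}|u(x)-\ub_1|^2\leq C\bigl(D+\|\nabla\om\|_{L^2}^2\bigr),
\end{equation}
and $\int_0^t\|\nabla\om\|_{L^2}^2\,ds\leq K$ by \eqref{enstrophy}. So $\int_0^t|u(s,0)|^2\,ds\leq C(E+K)$. The same argument applies at every point, and we conclude that $M\leq C(E+K)$. Combined with \eqref{EM}, this gives $M\leq CK$, and then $E\leq CK$.
\end{proof}

Since \eqref{main} is uniform in $\al$, the friction can be used to construct periodic solutions.

\begin{theorem}\label{thm:per}
Let $f$ be admissible and $T$-periodic in time. Then the Navier-Stokes system in \eqref{ns} has a $T$-periodic solution such that
\begin{equation*}
\nabla u,\ \nabla p\in L^\infty(0,T;L^2),\qquad\nabla^2u\in L^2(0,T;L^2),\qquad\sup_{x\in\R^2}\int_0^T|u(t,x)|^2\,dt<\infty .
\end{equation*}
If $f$ is independent of time, the solution can be chosen independent of time.
\end{theorem}

\begin{remark}
The condition on $\nabla p$ excludes a uniform pressure gradient. We make no assertion about the limit of $u$ as $|x|\to\infty$. For steady forces with compact support, existence is due to \cite{GKR}, where less regularity of $f$ is required.
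\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:per}.]
Let $0<\al\leq1$. By \eqref{energy} and \eqref{enstrophy}, the flow of \eqref{nsa} preserves the set
\begin{equation*}
\mathcal B=\bigl\{u_0\in H^1:\ \dive u_0=0,\ \|u_0\|_{L^2}\leq[f]/\al,\ \|\nabla u_0\|_{L^2}^2\leq[f]^2/(2\al)\bigr\},
\end{equation*}
which is convex and weakly compact. The map $u_0\mapsto u(T)$ is weakly continuous on $\mathcal B$, by local compactness of bounded sequences of regular solutions and by uniqueness. The Schauder-Tychonoff theorem gives a $T$-periodic solution $u^\al$. If $f$ is steady, the fixed point sets for the periods $2^{-n}$ are nested, compact and nonempty. A point of their intersection is a steady solution, which we take as $u^\al$.

We apply \eqref{main} with $t=nT$, divide by $n$ and let $n\to\infty$. This gives
\begin{equation*}
\int_0^T\|\nabla u^\al\|_{L^2}^2\,dt+\sup_{x\in\R^2}\int_0^T|u^\al(t,x)|^2\,dt\leq C(1+[f]^2)\,T .
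\end{equation*}
By \eqref{enstrophy} and periodicity, $\nabla u^\al$ is then bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, uniformly in $\al$. The pressure satisfies $\Delta p^\al=2\det\nabla u^\al+\dive f$. Wente's inequality $\|\det\nabla u\|_{\dot H^{-1}}\leq C\|\nabla u\|_{L^2}^2$ (see \cite{Wente,CLMS}) shows that $\nabla p^\al$ is bounded in $L^\infty(0,T;L^2)$.

Consequently, on every disc $B$, the family $u^\al$ is bounded in $L^2(0,T;H^2(B))$, and $\partial_tu^\al$ is bounded in $L^2(0,T;L^2(B))$. By the Aubin-Lions lemma, a subsequence converges in $L^2(0,T;H^1\loc)$ as $\al\to0$, while $\al u^\al\to0$. The limit is a periodic solution, and it inherits the bounds above.
\end{proof}

\section{Asymptotics for small forces}\label{sec:small}

In this section $\al=0$ and $f=\delta h$, where $h\in C_c^\infty(B_1;\R^2)$ is independent of time and $b=\int h\,dx\neq0$. Constants may now depend on $h$, but not on $\delta$ or $u_0$. We write
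\begin{equation*}
\ell=\log\frac1\delta,\qquad\Lambda=\frac\ell{4\pi}.
\end{equation*}

\begin{theorem}\label{thm:lamb}
There exist $\delta_0>0$ and $C$, depending only on $h$, with the following property. Let $0<\delta\leq\delta_0$, and let $u$ solve \eqref{ns} with any divergence free $u_0\in H^1$. Then
\begin{equation*}
\limsup_{t\to\infty}\frac1t\int_0^t\sup_{|x|\leq1}\bigl|u(s,x)-\delta\Lambda b\bigr|^2\,ds\leq C\delta^2\ell^{7/4}
\end{equation*}
and
\begin{equation*}
\limsup_{t\to\infty}\Bigl|\frac1t\int_0^t\|\nabla u\|_{L^2}^2\,ds-\delta^2\Lambda|b|^2\Bigr|\leq C\delta^2\ell^{1/2}.
\end{equation*}
\end{theorem}

\begin{remark}
In both statements the relative error tends to zero with $\delta$. Comparison with \eqref{stokes} shows that the flow saturates at the level which the Stokes flow reaches at time $\delta^{-2}$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lamb}.]
Take any sequence $t_n\to\infty$. Let $\langle F\rangle$ denote the limit of $t_n^{-1}\int_0^{t_n}F\,ds$ along a fixed free ultrafilter. This is a positive linear functional, and all the means used below are finite by Theorem \ref{thm:main} and \eqref{enstrophy}. It suffices to prove both estimates for $\langle\cdot\rangle$, with constants independent of the sequence. We set $U=\ub_1$ and $X=\langle D\rangle^{1/2}$.

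For $r=2^k$, let $N^r=\sum_{0\leq j<k}N(\cdot/2^j)$, so that $\Delta N^r=\varphi_1-\varphi_r$. By \eqref{defN}, the field $\nabla N^r$ is radial, is supported in $\{2/3\leq|x|\leq r\}$, and satisfies $|\nabla N^r|\leq1/(2\pi|x|)$. For a unit vector $a$, we thus have $\|a\cdot\nabla^\perp N^r\|_{L^2}^2\leq(4\pi)^{-1}\log(3r/2)$. By \eqref{bs},
\begin{equation}\label{sharp}
|U-\ub_r|^2\leq\frac{\log(3r/2)}{4\pi}\,D .
\end{equation}

\medskip
{\it Upper bounds.} Let $\rho\in[1/\delta,2/\delta)$ be a power of $2$. Then $\curl f=0$ for $|x|>\rho/2$. We apply Theorem \ref{thm:vel} on $[0,t]$ with $R$ of order $t^{3/4}$. Since $\|u(t)\|_{L^2}^2=O(t)$ by Theorem \ref{thm:main}, the terms containing $\ub_R$ and $\om(0)$ are $o(t)$. Therefore
\begin{equation}\label{urho}
\langle|\ub_\rho|^2\rangle^{1/2}\leq C(X+\delta),\qquad\langle|U|^2\rangle^{1/2}\leq(\sqrt\Lambda+C)X+C\delta,
\end{equation}
where the second bound follows from the first and \eqref{sharp}. By \eqref{poinc}, we have $|\int h\cdot u\,dx-b\cdot U|\leq C\sqrt D$. The energy identity \eqref{energy} now gives
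\begin{equation*}
X^2\leq\delta|b|\langle|U|^2\rangle^{1/2}+C\delta X\leq\delta\bigl(|b|\sqrt\Lambda+C\bigr)X+C\delta^2 .
\end{equation*}
We conclude that
\begin{equation}\label{upper}
X\leq\delta\bigl(|b|\sqrt\Lambda+C\bigr),\qquad\langle|U|^2\rangle^{1/2}\leq\delta\bigl(|b|\Lambda+C\sqrt\ell\bigr).
\end{equation}

\medskip
{\it Lower bounds.} Let $\sigma=2^k$ satisfy $1\leq\sigma\delta\ell^2<2$. From \eqref{incr}, \eqref{urho} and \eqref{upper}, we get
\begin{equation}\label{usigma}
\langle|\ub_\sigma|^2\rangle^{1/2}\leq C\delta\sqrt{\ell\log\ell}.
\end{equation}
Testing \eqref{ns} against $Y=-\PP(bN^\sigma)$, we obtain
\begin{equation}\label{test}
b\cdot(U-\ub_\sigma)=\delta\int h\cdot Y\,dx-\int(u\cdot\nabla u)\cdot Y\,dx-\frac d{dt}\int u\cdot Y\,dx .
\end{equation}
The last term has mean zero, because $\|u(t)\|_{L^2}=O(\sqrt t)$.

The field $Z=-\PP(bN)$ has bounded gradient. Since $N$ is radial, $Z(0)=-bN(0)/2=b\log2/(4\pi)$. As $Y=\sum_{0\leq j<k}Z(\cdot/2^j)$, we have $Y=b\log\sigma/(4\pi)+O(1)$ on $B_1$. Thus
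\begin{equation*}
\int h\cdot Y\,dx=|b|^2\Lambda+O(\log\ell).
\end{equation*}
By Lemma \ref{lem:nl} and \eqref{incr},
\begin{equation*}
\Bigl|\int(u\cdot\nabla u)\cdot Y\,dx\Bigr|\leq C\sum_{0\leq j<k}2^j\sqrt D\bigl(|\ub_{2^j}|+\sqrt D\bigr)\leq C\sigma\sqrt D\bigl(|\ub_\sigma|+\sqrt D\bigr).
\end{equation*}
By \eqref{upper} and \eqref{usigma}, the mean of the right-hand side is at most $C\sigma\delta^2\ell\sqrt{\log\ell}\leq C\delta$. Taking the mean of \eqref{test}, we arrive at
\begin{equation}\label{lower}
\langle b\cdot(U-\ub_\sigma)\rangle=\delta|b|^2\Lambda+O(\delta\log\ell).
\end{equation}

\medskip
{\it Conclusion.} By \eqref{sharp}, the left-hand side of \eqref{lower} is at most $|b|(\sqrt\Lambda+C)X$. Hence $X\geq\delta(|b|\sqrt\Lambda-C)$. Together with \eqref{upper}, this proves the second assertion.

Next, \eqref{usigma} and \eqref{lower} give $\langle b\cdot U\rangle\geq\delta|b|^2\Lambda-C\delta\sqrt{\ell\log\ell}$. Using \eqref{upper} once more, we find that
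\begin{equation*}
\langle|U-\delta\Lambda b|^2\rangle=\langle|U|^2\rangle-2\delta\Lambda\langle b\cdot U\rangle+\delta^2\Lambda^2|b|^2\leq C\delta^2\ell^{3/2}\sqrt{\log\ell}\leq C\delta^2\ell^{7/4}.
\end{equation*}
Finally, $\langle D+\|\nabla\om\|_{L^2}^2\rangle\leq C\delta^2\ell$ by \eqref{upper} and \eqref{enstrophy}. The first assertion now follows from \eqref{sob}.
\end{proof}

\end{document}
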